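\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\fz}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Diamonds and Lipschitz-free subspaces of $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B03; Secondary 46B85, 05C05, 30L05}
\keywords{Lipschitz-free spaces, subspaces of $L_1$, diamond graphs, random trees.}

\begin{abstract}
For a class of metric spaces which contains $\rr$-trees, doubling spaces and minor-free graph metrics, we characterize by a forbidden metric configuration those whose Lipschitz-free space is isomorphic to a subspace of an $L_1$-space. The Lipschitz-free space of every other member of the class contains those of all the diamond graphs, almost isometrically and almost $1$-complemented.
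\end{abstract}

\maketitle

\section{Introduction}

The Lipschitz-free space $\fz(M)$ of a metric space $M$ is the completion of the space of finitely supported measures of total mass zero, normed by duality with the $1$-Lipschitz functions. A Lipschitz map $f$ from $M$ to a Banach space induces an operator on $\fz(M)$, of norm $\mathrm{Lip}(f)$, which sends $\delta_x-\delta_y$ to $f(x)-f(y)$. Subsets of $M$ give isometric subspaces of $\fz(M)$.

Godard \cite{God} proved that $\fz(M)$ embeds isometrically into an $L_1$-space exactly when $M$ satisfies the four-point condition, that is, when $M$ is a subset of an $\rr$-tree. Isometric and almost isometric results for $\ell_1$ followed in \cite{DKP,APP}. For isomorphic embeddings, it is sufficient that $M$ embed into random trees \cite{Cha}; see \cite{LS,AM} for spaces which do. On the other hand $\fz(\rr^2)$ does not embed into $L_1$ \cite{NS}, and the free spaces of the diamond graphs $D_k$ do not embed with uniformly bounded distortion \cite{BGS}. Gartland and Ostrovskii \cite{GO} recently found the exact order of the distortion for grids, diamonds and other recursive families of graphs.

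Our aim is to show that, in a large class of spaces, diamonds are the only obstruction, and thereby to obtain an isomorphic counterpart of the four-point condition. We call these spaces \emph{sparse}. They include $\rr$-trees, doubling spaces, and weighted graphs excluding a fixed minor, planar graphs for instance. Roughly, a pair of points has rank $k+1$ if it is joined by two well-separated almost geodesic chains made of pairs of rank $k$. We prove in Theorem \ref{main} that \emph{for sparse $M$, the space $\fz(M)$ is isomorphic to a subspace of an $L_1$-space if and only if $M$ has bounded rank. Otherwise $\fz(M)$ contains every $\fz(D_k)$ almost isometrically and almost $1$-complemented, and does not even embed coarsely into a Hilbert space.}

We also show that the metric characterization does not extend to all spaces of finite Nagata dimension. It already fails for a subset of a product of two trees.

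Diamonds are known to be the obstruction to superreflexivity \cite{JS}, and our rank is a finite relative of Ostrovskii's thick families of geodesics \cite{Ost}. The difference is that our two chains may be arbitrarily close to each other, provided their steps are shorter still.

\section{Preliminaries}

This section defines rank and sparsity, gives the main examples, and constructs the random partitions needed later.

A \emph{chain} is a finite nonempty sequence of points, consecutive repetitions being deleted. Its \emph{steps} are the pairs $\sigma=(\sigma^-,\sigma^+)$ of consecutive points, and its \emph{length} is the sum of the numbers $|\sigma|=d(\sigma^-,\sigma^+)$. A \emph{subchain} is obtained by deleting intermediate points. In computing distances, steps and chains are regarded as sets. Balls are closed.

\begin{defn}\label{rank}
Let $0<\eps<1$. Every pair of distinct points has $\eps$-rank at least $0$. Such a pair $(x,y)$ has \emph{$\eps$-rank at least $k+1$} if there are chains $C_0,C_1$ from $x$ to $y$, of length at most $(1+\eps)d(x,y)$, such that the good steps of each have total length at least $(1-\eps)d(x,y)$. Here a step $\sigma$ of $C_i$ is \emph{good} if it has $\eps$-rank at least $k$ and
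$$|\sigma|\le\eps\, d(\sigma,C_{1-i}).$$
We say that $M$ has \emph{bounded rank} if, for some $\eps$ and $k$, no pair has $\eps$-rank at least $k$.
\end{defn}

\begin{defn}\label{sparse}
Let $m:(0,1)\to\nn$. A finite metric space is \emph{$m$-sparse} if for all $r>0$ and $\xi\in(0,1)$ there is a family of pairs of subsets $(A,Z)$, with $Z\subset A$, coloured with $m(\xi)$ colours, such that:
\begin{enumerate}
\item $\diam Z\le\xi r$;
\item $d(A,A')>r/m(\xi)$ for distinct pairs $(A,Z)$, $(A',Z')$ of the same colour;
\item every chain of length at most $r$ whose steps are at most $r/m(\xi)$ lies in some $A$ and meets the corresponding $Z$.
\end{enumerate}
A metric space is \emph{sparse} if all its finite subsets are $m$-sparse for one function $m$.
\end{defn}

This property passes to subsets. If $d$ is $m$-sparse and $d\le\omega\le Ld$, then the metric $\omega$ is sparse with the function $m(\xi/L)$.

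\begin{prop}
Doubling spaces are sparse. So is any space whose finite subsets embed isometrically into finite weighted graphs with no $K_h$ minor, for a fixed $h$.
\end{prop}

\begin{proof}
In the first case, let $p$ run over a maximal $\xi r/2$-separated set, and put $A=B(p,2r)$, $Z=B(p,\xi r/2)$. A bounded number of colours makes centres of the same colour more than $5r$ apart.

In the second case it suffices to treat the graph itself. Put $\rho=\xi r/3$. By the theorem of Bourneuf and Pilipczuk on weak colouring numbers \cite[Section 2]{BP}, the vertices have a totally ordered partition into parts of diameter at most $\rho$ with the following property. For each part $Q$, at most $c=c(h,\xi)$ parts $P$ can be reached from $Q$ by a path of length at most $4r$ meeting no part earlier than $P$.

Let $V_P$ be the set of vertices reachable from $P$ by a path of length at most $2r$ meeting no earlier part. Each $V_Q$ meets fewer than $c$ earlier sets $V_P$, so we can use $c$ colours and make sets of the same colour disjoint. Put
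$$A_P=\{x: B(x,\rho)\subset V_P\},\qquad Z_P=\{x\in A_P: d(x,P)\le\rho\},$$
and take $m(\xi)\ge\max(c,3/\xi)$. Then (1) and (2) hold. Given a chain as in (3), let $U$ be its $\rho$-neighbourhood and $P$ the first part meeting $U$. Any two vertices of $U$ are joined inside $U$ by a path of length at most $r+2\rho$. Hence $U\subset V_P$, which gives (3).
\end{proof}

The next lemma is a variable-scale form of the usual passage from coloured covers to random partitions; compare \cite{NSi}.

\begin{lem}\label{part}
There are $\tau_0,K_0>0$, depending only on $m$, with the following property. Let $M$ be finite and $m$-sparse, let $\rho:M\to(0,\infty)$ be $1$-Lipschitz, and let $\ell$ be a pseudometric with $\ell(x,y)\ge d(x,y)-\tau_0\rho(x)$ for all $x,y$. Then there is a random partition $\pp$ of $M$ such that
$$\pp(x)\subset B(x,\rho(x)/4),\qquad \Pr[\pp(x)\ne\pp(y)]\le K_0\,\ell(x,y)/\rho(x).$$
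\end{lem}

\begin{proof}
Put $m_0=m(1/2)$ and $\tau_0=1/(120m_0)$. For each $r=2^j$ take the family given by $\xi=1/2$, and consider the sets $U=Z\cap\{10r\le\rho<20r\}$. Together they cover $M$. The type of $U$ consists of its colour and the parity of $j$. Two sets of the same type, with scales $r\ge r'$, are more than $r/m_0$ apart.

Choose $t$ uniformly in $[0,1]$ and put $U^+=\{y:\ell(y,U)\le tr/(6m_0)\}$. This set lies within distance $r/(3m_0)$ of $U$. So sets $U^+$ of the same type are disjoint, even for $t=1$. Moreover $\diam U^+\le2r$, and $9r\le\rho\le21r$ on $U^+$. Put two points in the same cell when they belong to the same sets $U^+$. The first assertion follows.

If $d(x,y)>\rho(x)/2$, then $\ell(x,y)\ge\rho(x)/4$ and the second assertion is trivial. Otherwise at most $6m_0$ sets can contain $x$ or $y$. Each has $r\ge\rho(x)/42$, and separates $x$ from $y$ with probability at most $6m_0\ell(x,y)/r$.
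\end{proof}

\section{Lipschitz-free spaces of spaces of unbounded rank}

We now turn pairs of high rank into copies of $\fz(D_k)$. Sparsity plays no role here.

Let $G$ be a weighted graph with two terminals $s,t$ at distance $1$, and write $e=\delta_t-\delta_s$. The graph $\mathrm{Ser}(G)$ consists of two copies of $G$, scaled by $1/2$ and placed end to end. The graph $\mathrm{Par}(G)$ consists of two copies glued at both terminals. The diamond $D_0$ is one edge, and $D_{k+1}=\mathrm{Par}(\mathrm{Ser}(D_k))$. As a metric space, a graph is its vertex set.

\begin{thm}\label{copies}
If a metric space $M$ does not have bounded rank, then for all $k$ and $\eta>0$ the space $\fz(M)$ has a $(1+\eta)$-complemented subspace which is $(1+\eta)$-isomorphic to $\fz(D_k)$.
\end{thm}

\begin{proof}
Fix a $1$-Lipschitz function $\ph$ on $M$. For $\eta\le1$, call a map $p$ from $M\times\rr$ to a Banach space \emph{$\eta$-flat} if it is $\eta$-Lipschitz in the first variable and $1$-Lipschitz in the second. The map $x\mapsto p(x,\ph(x))$ then induces an operator $\widehat p$ on $\fz(M)$ of norm at most $1+\eta$.

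Let $G$ be the graph reached after $n$ operations in the construction of the diamonds. Let $\eps\le1/18$, and let the constants in $O(\cdot)$ depend only on $n$. We prove the following by induction on $n$.

\smallskip
\noindent\emph{Claim. Let $\sigma=(a,b)$ have $\eps$-rank at least $n$, and let $I\subset(\ph(a),\ph(b)]$ be an interval, possibly empty. There are an operator $S:\fz(G)\to\fz(M)$ and a map $q:M\times\rr\to\fz(G)$ such that:}
\begin{itemize}
\item[(a)] \emph{$Se=\delta_b-\delta_a$ and $\|S\|\le(1+O(\eps))|\sigma|$;}
\item[(b)] \emph{$q(x,u)=0$ for $u\notin I$, and $ue+q(x,u)$ is $O(\eps)$-Lipschitz in $x$ and $1$-Lipschitz in $u$;}
\item[(c)] \emph{if $J:\fz(G)\to Y$ is a linear contraction, $p:M\times\rr\to Y$ is $\eta$-flat, and $p(x,u)-J(ue+q(x,u))$ is constant in $u\in I$ for each $x\in B(a,3|\sigma|)$, then}
$$\big\|\widehat pS-|\sigma|J\big\|=O\big(|\sigma|-|I|+(\eps+\eta)|\sigma|\big).$$
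\end{itemize}

For $n=0$, (a) defines $S$ and we take $q=0$. Up to an error $\eta|\sigma|$, the vector $\widehat pSe$ equals $p(a,\ph(b))-p(a,\ph(a))$, which is within $|\sigma|-|I|$ of $|I|Je$. This gives (c).

Now let $G'$ be $\mathrm{Par}(G)$ or $\mathrm{Ser}(G)$, with terminal vector $e'$. The two copies of $G$ give isometries $J_0,J_1:\fz(G)\to\fz(G')$. We have $e'=J_0e=J_1e$ in the first case and $e'=(J_0e+J_1e)/2$ in the second. An operator $S$ on $\fz(G')$ is specified by $SJ_0$ and $SJ_1$, subject only to $SJ_0e=SJ_1e$ in the first case. Since each edge belongs to one of the copies, $\|S\|=\max_i\|SJ_i\|$.

Take chains $C_0,C_1$ for $\sigma$ as in Definition \ref{rank}. In each chain, the steps that are not good have total length at most $2\eps|\sigma|$, and all steps have length at most $2\eps|\sigma|$. For a step $\pi$, put $I_\pi=I\cap(v,\ph(\pi^+)]$, where $v$ is the maximum of $\ph$ along its chain up to $\pi^-$. For each chain these intervals partition $I$ in order, so that
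\begin{equation}\label{def}
\sum_\pi(|\pi|-|I_\pi|)=O(|\sigma|-|I|+\eps|\sigma|).
\end{equation}
For good $\pi$, induction provides $S_\pi$ and $q_\pi$, and (b) gives $\|q_\pi\|\le2|\pi|$. For the other steps put $q_\pi=0$ and $S_\pi\mu=\langle d(s,\cdot),\mu\rangle(\delta_{\pi^+}-\delta_{\pi^-})$.

\emph{Parallel case.} For good $\pi$ choose a $6\eps/|\pi|$-Lipschitz function $\chi_\pi:M\to[0,1]$ which equals $1$ on $B(\pi^-,3|\pi|)$ and vanishes off $B(\pi^-,|\pi|/(3\eps))$. Put
$$SJ_i=\sum_{\pi\in C_i}S_\pi,\qquad q(x,u)=\sum_{i=0,1}\ \sum_{\pi\in C_i\text{ good}}\chi_\pi(x)J_iq_\pi(x,u).$$
Functions $\chi_\pi$ from different chains have disjoint supports. So the derivative of $ue'+q$ in $u$ is, almost everywhere, a convex combination of $e'$ and one vector $J_i(e+\partial_uq_\pi)$. For fixed $u$ at most two terms of $q$ are nonzero, and each is $O(\eps)$-Lipschitz in $x$. Thus (a) and (b) hold.

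\emph{Series case.} Cut $C_0$ into consecutive chains $C^0,C^1$, each of length $(1/2+O(\eps))|\sigma|$. Let $I^0,I^1$ be the corresponding parts of $I$. Before applying the induction hypothesis, shorten the longer of $I^0,I^1$ so that $|I^0|=|I^1|$, and intersect the $I_\pi$ with the new intervals. This preserves \eqref{def}. Put
$$SJ_i=2\sum_{\pi\in C^i}S_\pi,\qquad q(x,u)=\sum_{i=0,1}\Big(\big|I^i\cap(-\infty,u]\big|\,(J_ie-e')+\sum_{\pi\in C^i}J_iq_\pi(x,u)\Big).$$
Again (a) and (b) hold.

In both cases, let $\pi$ be a good step used in $SJ_i$. Then $B(\pi^-,3|\pi|)\subset B(a,3|\sigma|)$, and for $x$ in the smaller ball $ue'+q-J_i(ue+q_\pi)$ is constant on $I_\pi$. So if $p$ and $J$ are as in (c), the induction hypothesis applies to $p$, $JJ_i$ and $\pi$. Any other step satisfies $\|\widehat pS_\pi-|\pi|JJ_i\|\le3|\pi|$. Summing and using \eqref{def} proves (c), and the claim.

Finally take $G=D_k$, $\ph=d(a,\cdot)$, $I=(0,|\sigma|]$, $J=\mathrm{Id}$ and $p=ue+q$, with $\eps$ small. The operator $P=\widehat p/|\sigma|$ satisfies $\|PS-\mathrm{Id}\|=O(\eps)$ and $\|P\|\|S\|\le1+O(\eps)$. The required subspace is the range of $S$, and $S(PS)^{-1}P$ is the projection.
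\end{proof}

\section{Sparse spaces of bounded rank}

Here we prove the converse, by constructing trees. A \emph{random tree on} a finite metric space $X$ is a random finite tree $T$, with nonnegative edge lengths, which contains $X$ among its vertices and satisfies $d_T\ge d$ on $X$.

\begin{thm}\label{trees}
Given $m$, $\eps$ and $k\ge1$, there is $\Lambda$ such that every finite $m$-sparse space with no pair of $\eps$-rank at least $k$ carries a random tree with $\ee\,d_T\le\Lambda d$.
\end{thm}

We first change the metric so that nearby geodesics must merge, in the spirit of Enflo's renorming theorem \cite{Enf}. Next we show that the geodesics towards one point fit into a random tree. Sparsity allows us to treat all geodesics at one scale in this way. What remains gains a fixed factor in length, and this makes the costs of successive generations summable.

\begin{defn}
A \emph{$\theta$-strip} consists of points $x_0,\dots,x_n,y_0,\dots,y_n$ and a number $h>0$ such that, for all $i,j$,
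\begin{gather*}
d(x_i,x_{i+1}),\ d(y_i,y_{i+1})\le(1+\theta)h,\qquad d(x_0,x_n)\ge(1-\theta)nh,\\
d(x_0,y_0),\ d(x_n,y_n)\le\theta nh,\qquad d(x_i,y_j)\ge h/\theta.
\end{gather*}
\end{defn}

\begin{lem}\label{renorm}
Let $M$ be finite with no pair of $\eps$-rank at least $k$. Put $\eta=\eps/10$ and $\theta=\eta^k/100$. There is a metric $\omega$ with $d\le\omega\le2d$ which has no $\theta$-strip.
\end{lem}

\begin{proof}
Give a pair $\sigma$ of $\eps$-rank exactly $j$ the weight $(1+\eta^{j+1})|\sigma|$, and let $\omega$ be the resulting shortest path metric. Suppose that $\omega$ has a $\theta$-strip. Put $D=d(x_0,x_n)$, and let $j<k$ be the rank of $(x_0,x_n)$. Note that $nh\le2D$ and $\theta n\ge1$.

In $(x_0,\dots,x_n)$ and $(x_0,y_0,\dots,y_n,x_n)$, replace every step by a chain of least weight. We obtain chains $C_0,C_1$ of weight at most
$$(1+3\theta)nh\le(1+5\theta)\,\omega(x_0,x_n)\le(1+2\eta^{j+1})D.$$
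Their lengths therefore lie between $D$ and $(1+\eps)D$. Steps of rank less than $j$ have weight at least $(1+\eta^j)|\sigma|$, so their total length in either chain is at most $2\eta D$.

If $4\theta n\le i\le n-4\theta n$, then $x_i$ is at $\omega$-distance at least $2\theta nh$ from $x_0$ and $x_n$. Consider the new steps coming from $(x_i,x_{i+1})$ for these $i$, and from all $(y_i,y_{i+1})$. Each has length at most $2h$ and is at $\omega$-distance at least $h/\theta-4h\ge4h/\eps$ from the other chain. The remaining steps of either chain have total length at most $20\theta nh\le40\theta D$. Since $2\eta+40\theta\le\eps$, the pair $(x_0,x_n)$ has rank at least $j+1$, a contradiction.
\end{proof}

It suffices to prove Theorem \ref{trees} for $\omega$. So, after changing $m$, we assume for the rest of this section that $(M,d)$ is finite, $m$-sparse and has no $\theta$-strip, where $\theta\le1/100$. We put $\kappa=\theta/10$. All constants below depend only on $m$ and $\theta$. When a point $z$ is fixed, we write $\ph=d(z,\cdot)$.

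\begin{lem}\label{merge}
There is a constant $K\ge1$ with the following property. Let $E:[0,H]\to(0,\infty)$ be $K^{-2}$-Lipschitz. Let $X,Y:[0,H]\to M$ both end at $z$ and both satisfy
$$|\ph(X_t)-(H-t)|\le E(t),\qquad d(X_t,X_{t'})\le(1+2\kappa)(t'-t)+E(t)\quad(t\le t').$$
Then $g(t)=d(X_t,Y_t)$ is at most $W(t)=KE(t)+(Kg(0)-t/K)_+$.
\end{lem}

\begin{proof}
Put $\alpha=\theta/4$ and choose $K$ with $1/K+2/(\alpha K^2)\le\theta^2\alpha/14$. If the conclusion fails, choose $t_1$ at which $g-W$ exceeds half its supremum. Put $\gamma=g(t_1)>W(t_1)$ and $h=\theta\alpha\gamma/7$. As $W$ is $2/K$-Lipschitz, for $|t-t_1|\le2\gamma/\alpha$ we have $g(t)\le3\gamma$ and $E(t)\le\theta h/2$. In this range $g$ changes by at most $3h$ in time $h$.

Move from $t_1$ in both directions by increments $h$, and stop as soon as $g(t)\le\alpha\gamma$ or $|t-t_1|\ge\gamma/\alpha$. We stop before leaving $[0,H]$. Indeed, within $h$ of $H$ we would have $g\le3h$. If we come within $h$ of $0$, then $\gamma>Kg(0)-t_1/K$ gives $g(0)\le h$, so that $g\le4h\le\alpha\gamma$ there.

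Let $x_i,y_i$ $(0\le i\le n)$ be the values of $X,Y$ at the visited times, in increasing order. The two conditions in the first line of the definition of a strip hold. At each end, either $g\le\alpha\gamma$ and $nh\ge\gamma/4$, or $g\le3\gamma$ and $nh\ge\gamma/\alpha$. In both cases $g\le\theta nh$. Finally $d(x_i,y_i)\ge\alpha\gamma-3h\ge\alpha\gamma/2$, whence
$$d(x_i,y_j)\ge\max\big(|i-j|h-\theta h,\ \alpha\gamma/2-2|i-j|h\big)\ge\alpha\gamma/7=h/\theta.$$
We have found a $\theta$-strip.
\end{proof}

Fix an even integer $N\ge\max(32,20K^3,5/\kappa)$, so large that $p=10KK_0/N$ satisfies $4p^2\le\min(p,1/(2N))$. Put $\zeta=N^{-5}$.

\begin{defn}\label{res}
Fix $z\in M$. A step $\sigma$ is \emph{straight} if $|\sigma|\le(1+\kappa)(\ph(\sigma^-)-\ph(\sigma^+))$, and a chain is straight if all its steps are. Put $s_z(z)=0$ and, for $x\ne z$,
$$s_z(x)=\min_C\ \max_{\sigma\in C}\ \big(|\sigma|-\zeta(\ph(x)-\ph(\sigma^-))\big),$$
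where $C$ runs over the straight chains from $x$ to $z$.
\end{defn}

The chain $(x,z)$ is straight, so $s_z(x)$ is defined. It measures how finely $x$ can be joined to $z$.

\begin{lem}\label{root}
For every $z$ there is a random tree on $M$ with
$$\ee\,d_T(x,y)\le K_1\big(d(x,y)+s_z(x)+s_z(y)\big),$$
where $K_1$ is a constant.
\end{lem}

\begin{proof}
Write $s=s_z$. For $x\ne z$ let $f(x)$ be the second point of an optimal chain. The step $(x,f(x))$ is straight, its length is at most $s(x)$, and
$$s(f(x))\le s(x)+\zeta(\ph(x)-\ph(f(x))).$$
Put $M_0=\{z\}$ and $M_u=\{x\ne z:\ph(f(x))<u\le\ph(x)\}$ for $u>0$. The \emph{size} of $x\in M_u$ at height $u$ is $s(x)+\zeta(\ph(x)-u)$. For $j\in\zz$, a \emph{$j$-time} is a height which is a positive multiple of $N^{j+2}$. For each $j$-time $u$, Lemma \ref{part} with $\rho=N^{j+1}$ and $\ell=d$ gives a partition $\pp_{j,u}$. We take these partitions independent.

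\emph{The process.} Let the height $u$ decrease to $0$ at unit speed. A particle starts from each point $x$ at height $\ph(x)$, and always occupies a point of $M_u$. At each later height it applies two rules in order.
\begin{itemize}
\item If it is at $x$ and $u=\ph(f(x))$, it \emph{advances} to $f(x)$.
\item If, for some $j$, $u$ is a $j$-time and its size lies in $(N^{j-1}/4,N^j]$, it takes the largest such $j$ and makes a \emph{jump of level $j$}. That is, it moves to the point of $M_u$ of least size in its cell of $\pp_{j,u}$. Ties are broken by a fixed order.
\end{itemize}
The size of a particle never increases faster than at rate $\zeta$. Particles which meet stay together, and all end at $z$.

Moves can occur at only finitely many heights, among which we count all values of $\ph$. Take as vertices the pairs $(x,u)$, with $u$ such a height and $x\in M_u$. Join each to the pair reached after the moves at the next such height, by an edge whose length is the distance between the two points. Identifying $x$ with $(x,\ph(x))$, we obtain a random tree on $M$. The distance $d_T(x,y)$ is at most the length travelled by the two particles until they meet.

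\emph{Length travelled.} Suppose that a particle has size at most $S$, and during the next $t$ units of time makes only jumps of level at most $i$. We show that it travels at most
\begin{equation}\label{len}
(1+2\kappa)t+S+8N^{i+1}.
\end{equation}
If the first move is an advance, it costs at most $S$. An advance following an advance costs at most $1+\kappa$ times the time between them. A jump of level $j$, together with an advance following it, costs at most $2N^{j+1}$. It remains to bound $\sum N^j$ over the jumps.

The first jumps of each level contribute at most $2N^i$. Any other jump of level $j$ is preceded, within our time interval, by a period of length $N^{j+2}$ during which the size exceeds $N^{j-1}/8$. Consider first the periods during which the size also stays at most $4N^j$. Almost every instant belongs to at most two of them, so they contribute at most $2t/N^2$. During each other period the size falls across $[N^j,4N^j]$. The total decrease of $\min(\text{size},4N^i)$ is at most $4N^i+\zeta t$, so these periods contribute at most a third of that. Altogether $2N\sum N^j\le8N^{i+1}+5t/N$, which proves \eqref{len}.

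The bound still holds if all jumps are suppressed from some moment on. Also $0\le\ph(x)-u\le s(x)$ on $M_u$. So Lemma \ref{merge} applies to two particles as above, with $E(t)=S+\zeta t+8N^{i+1}$. If they start at distance at most $G$, their distance after time $t$ is at most
\begin{equation}\label{gap}
K(S+\zeta t+8N^{i+1})+(KG-t/K)_+.
\end{equation}
This also bounds their distance just before any jumps made at time $t$, whatever the level of those jumps.

\emph{Meeting.} We prove the following by induction on $j$.
\begin{itemize}
\item[$(*_j)$] Suppose that, after the moves at a $j$-time, two particles have sizes at most $N^j/2$ and distance at most $10KN^{j+1}$. Suppose also that they cannot make a jump of level above $j$ in the next $3N^{j+2}$ units of time. Then they meet within that time with probability at least $1-4p^2$.
\end{itemize}
This is vacuous for very negative $j$, and trivial if height $0$ is reached. The sizes stay at most $N^j$. By \eqref{gap} with $i=j-1$, the distance is at most $10KN^j$ just before the jumps at the next $j$-time. It is therefore at most $10KN^{j+1}$ after them, and the same argument applies to the second $j$-time.

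At each of these two times, given the past, the particles share a cell of $\pp_{j,u}$ with probability at least $1-p$. In that case either both make a jump of level $j$ and meet, or both end with size at most $N^{j-1}/4$. In the second event, wait for time $N^{j+2}/2$. We are then at a $(j-1)$-time, the sizes are at most $N^{j-1}/2$, and by \eqref{gap} the distance is at most $10KN^j$. The next $3N^{j+1}$ units contain no $j$-time, so $(*_{j-1})$ applies. Each of the two trials thus fails with conditional probability at most $p+4p^2\le2p$. This proves $(*_j)$.

\emph{Conclusion.} Let $x\ne y$, with $\ph(x)\ge\ph(y)$. Put $\Delta=d(x,y)+s(x)+s(y)$, and let $j_0$ be least with $N^{j_0}\ge40N^2\Delta$. Down to height $\ph(y)$ the first particle has size at most $\Delta$, so by \eqref{len} it travels at most $39N^2\Delta$. Count time from this height, and let $j\ge j_0$.

Up to time $6N^{j+2}$ both sizes are at most $N^{j-1}/4$, so all jumps have level below $j$. By \eqref{gap}, $(*_j)$ applies at the $j$-time reached during $[2N^{j+2},3N^{j+2})$, unless the process has ended. These trials occupy disjoint periods. So the particles have not met by time $6N^{j+2}$ with probability at most $(2N)^{-(j-j_0+1)}$. If they have met, \eqref{len} gives $d_T(x,y)\le30N^{j+2}$. Hence
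$$\ee\,d_T(x,y)\le60N^{j_0+2}\le2400N^5\Delta.\qedhere$$
\end{proof}

We now define the generations. Choose, in this order,
$$\xi=\frac{\kappa\zeta}{10^4},\quad m_1=m(\xi),\quad\beta=\min\Big(\frac{\kappa\zeta}{400},\frac1{2m_1}\Big),\quad\tau=\min\Big(\tau_0,\frac\beta2\Big),\quad c=\frac\tau{16m_1}.$$
For each $r\in2^\zz$ fix a family as in Definition \ref{sparse}, with all $Z$ nonempty, and choose a point $z$ in each $Z$. With $d_0$ the least positive distance in $M$, put
\begin{gather*}
\widetilde A=\{x\in B(z,3r): d(x,A)\le r/(4m_1)\},\\
h_A(x)=\min_{y\in\widetilde A}\big(d(x,y)+\max(s_z(y),d_0)\big).
\end{gather*}

Let $\rho$ be a positive $1$-Lipschitz function. Call a pair $(A,Z)$ of scale $r$ \emph{active} if $\tau\rho(z)\le r\le20\tau\rho(z)$. Then $0.7\rho(z)\le\rho\le1.3\rho(z)$ on $\widetilde A$. The \emph{type} of the pair consists of its colour and of $\log_2r$ modulo $7$. Number the types from $1$ to $n=7m_1$.

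Two active pairs of the same type, with scales $r\ge r'$, satisfy $d(\widetilde A,\widetilde A')>8c\rho(z)$. For $r=r'$ this follows from Definition \ref{sparse}(2). Otherwise it follows from $\rho(z')\le\frac{20}{128}\rho(z)$. Consequently,
\begin{equation}\label{one}
\text{each ball $B(x,2c\rho(x))$ meets at most one active $\widetilde A$ of each type.}
\end{equation}
Put $\rho^0=c\rho$. Let $\rho^i$ be the minimum of $\rho^{i-1}$ and of the functions $h_A$ of the active pairs of type $i$. All these functions are positive and $1$-Lipschitz. Finally put
$$\rho_0=4\diam M,\qquad\rho_{g+1}=(\rho_g)^n\le c\rho_g,$$
where the superscript is the index just defined.

A pair $\sigma$ is \emph{$g$-coarse} if $|\sigma|\ge\tau\max(\rho_g(\sigma^-),\rho_g(\sigma^+))$. Let $g(\sigma)$ be the first such $g$, and put
$$\lambda=\frac{1+\tau}{1+\beta}<1,\qquad L_g(\sigma)=2|\sigma|\,\lambda^{(g(\sigma)-g)_+}.$$
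Extend $L_g$ additively to chains. Although it discounts short steps exponentially, it still controls distances at the scale $\rho_g$.

\begin{lem}\label{gain}
Every chain $C$ from $a$ to $b$ satisfies $L_g(C)\ge d(a,b)-\tau\rho_g(a)$.
\end{lem}

\begin{proof}
For large $g$ all pairs are coarse and this is clear. We argue by downward induction. Write $L,\rho$ for $L_g,\rho_g$ and $L',\rho'$ for $L_{g+1},\rho_{g+1}$. By symmetry, the error term in the induction hypothesis may be taken at either end.

\emph{Step 1. If $(A,Z)$ is active and $C\subset\widetilde A$ goes from $a\ne z$ to $z$, then $L'(C)\ge(1+\kappa\zeta/64)\ph(a)$.}

Take a maximal straight subchain of $C$, with steps $\sigma_1,\sigma_2,\dots$, and put $v_i=|\sigma_i|+\zeta\ph(\sigma_i^-)$. Call $\sigma_i$ a \emph{leader} if $v_i\ge v_j$ for all $j\ge i$. The last step is a leader. If $\sigma_j$ is the first leader with $j\ge i$, then $v_i\le v_j$, so that $\ph(\sigma_i^-)-\ph(\sigma_j^+)\le2|\sigma_j|/\zeta$. Hence the leaders have total length at least $\zeta\ph(a)/2$. By Definition \ref{res}, a leader $\sigma$ satisfies $s_z(\sigma^-)\le|\sigma|$. Thus $\rho'(\sigma^-)\le|\sigma|$ and $\rho'(\sigma^+)\le2|\sigma|$.

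We claim that the portion of $C$ spanned by a leader $\sigma$ has $L'$-length at least
$$\ph(\sigma^-)-\ph(\sigma^+)+(\kappa/16-3\tau)|\sigma|.$$
Suppose first that it contains a point $x$ at distance at least $|\sigma|/8$ from both ends. By maximality, one of $(\sigma^-,x)$ and $(x,\sigma^+)$ is not straight, so its length exceeds the drop of $\ph$ along it by at least $\kappa|\sigma|/16$. The induction hypothesis, applied on both sides of $x$, gives the claim. If there is no such point, the portion contains a step of length at least $3|\sigma|/4$, with $\rho'\le3|\sigma|$ at its ends. That step is $(g+1)$-coarse and alone has $L'$-length at least $3|\sigma|/2$.

The portion spanned by the run of non-leaders preceding $\sigma$ has $L'$-length at least the drop of $\ph$ minus $\tau|\sigma|$. Summing, and using $\kappa/16-4\tau\ge\kappa/32$, completes Step 1.

\emph{Step 2. If $D=d(a,b)\in[\tau\rho(a),3\tau\rho(a)]$ and $C\subset B(a,D)$, then $L'(C)\ge(1+\beta)D$.}

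Choose $r\in2^\zz\cap[2D,4D)$ and put $h=r/(4m_1)$. On $C$ we have $\rho'\le c\rho\le h$. Form a subchain $C'$ by passing each time to the first later point at distance at least $h$, or to the final point if there is none. There are three cases.

If $C'$ is longer than $r$, the induction hypothesis, applied to the portion spanned by each step, gives $L'(C)\ge(1-\tau)r-\tau h\ge(1+\beta)D$.

Suppose that $C'$ has a step $\sigma$ longer than $4h$. The last step of $C$ spanned by $\sigma$ has length at least $|\sigma|-h$ and is $(g+1)$-coarse. Its $L'$-length is thus at least $|\sigma|+2h$. Applying the induction hypothesis before and after $\sigma$, we get $L'(C)\ge D+2h-2\tau h\ge(1+\beta)D$.

Otherwise $C'$ lies in some $A$ of scale $r$ and meets $Z$ at a point $z'$. As $d(a,z)\le r$, this pair is active and $C\subset\widetilde A$. One end of $C$ is at distance at least $D/2$ from $z$. Apply Step 1 to the portion from that end to $z'$, followed by $z$. Apply the induction hypothesis to the other portion. We obtain
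$$L'(C)\ge\ph(a)+\ph(b)+\kappa\zeta D/128-3\xi r-\tau h\ge(1+\beta)D.$$

\emph{Step 3.} We prove the lemma for $g$ by induction on the number of steps. We may assume $d(a,b)>\tau\rho(a)$. Let $a'$ be the first point of $C$ at distance at least $\tau\rho(a)$ from $a$. If some step $\sigma$ up to $a'$ is $g$-coarse, then
$$L(C)\ge2|\sigma|+d(\sigma^+,b)-\tau\rho(\sigma^+)\ge d(\sigma^-,b)\ge d(a,b)-\tau\rho(a).$$
If not, then $L=\lambda L'$ on these steps and $d(a,a')\le3\tau\rho(a)$. Step 2 gives
$$L(C)\ge(1+\tau)d(a,a')+d(a',b)-\tau\rho(a')\ge d(a,b)-\tau\rho(a).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
We use a hierarchy of random partitions, as in \cite{Bar}, and connect the cells by the trees of Lemma \ref{root}. List the functions $\rho_g,(\rho_g)^0,\dots,(\rho_g)^{n-1}$, for $g=0,1,\dots$, as $\psi_0\ge\psi_1\ge\cdots$. Then $\sum_{j\ge i}\psi_j=O(\psi_i)$.

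We first show that any $X\subset B(x_0,\psi_i(x_0)/4)$ carries a random tree $T_X$ with
\begin{equation}\label{local}
\ee\,d_{T_X}(x,y)=O(d(x,y)+\psi_{i+1}(x)).
\end{equation}
If $\psi_{i+1}\ge c\psi_i(x_0)/2$ on $X$, a star centred at $x_0$ will do. Otherwise $\psi_i=\rho^{j-1}$ and $\psi_{i+1}=\rho^j$, where $\rho$ is some $\rho_g$ and $j\ge1$. If $\widetilde A$ misses $B(x_0,2c\rho(x_0))$, then $h_A\ge\psi_i$ on $X$. So by \eqref{one}, $\psi_{i+1}=\min(\psi_i,h_A)$ on $X$ for a single $A$. As $h_A<\psi_i(x_0)/2$ somewhere on $X$, we have $h_A\le\psi_i(x_0)\le2\psi_i$ on $X$, and hence $h_A\le2\psi_{i+1}$. Take the tree of Lemma \ref{root} for the corresponding $z$. Attach each $x\in X$ as a new leaf, by an edge of length $d(x,y)$, to a point $y$ realizing $h_A(x)$. This gives \eqref{local}.

Let $\ell_g$ be the shortest path metric of $L_g$. If $\psi_i$ is one of $(\rho_g)^0,\dots,(\rho_g)^n$, Lemma \ref{gain} allows us to apply Lemma \ref{part} to $\psi_i$ and $\ell_{g+1}$. Call the resulting partition $\pp_i$. Let $\mathcal Q_0=\{M\}$, and let $\mathcal Q_i$ be the common refinement of $\pp_1,\dots,\pp_i$. Stop at a level where all cells must be singletons.

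For each cell $X\in\mathcal Q_i$ choose a point $x_X\in X$ and a tree $T_X$ as in \eqref{local}. Whenever $Y\in\mathcal Q_{i+1}$ lies in $X$, glue $T_Y$ to $T_X$ at their vertices $x_Y$. Identify the points of $M$ with their copies at the last level. The result is a random tree $T$ on $M$.

Let $\sigma=(x,y)$, and condition on the partitions. If $x$ and $y$ are first separated by $\pp_i$, then \eqref{local} shows that $d_T(x,y)$ has expectation
$$O\Big(|\sigma|+\sum_{j\ge i}(\psi_j(x)+\psi_j(y))\Big)=O(|\sigma|+\psi_i(x)).$$
It remains to bound $\sum_i\psi_i(x)\Pr[\pp_i(x)\ne\pp_i(y)]$. The terms after $\rho_{g(\sigma)}$ add up to $O(\rho_{g(\sigma)}(x))=O(|\sigma|)$. By Lemma \ref{part}, the others add up to at most
$$(n+1)K_0\sum_{g\le g(\sigma)}L_g(\sigma)\le\frac{2(n+1)K_0}{1-\lambda}\,|\sigma|.\qedhere$$
\end{proof}

\section{Characterization of Lipschitz-free subspaces of $L_1$}

We now combine the two preceding sections. We use the fact that the spaces $\fz(D_k)$ do not embed into $L_1$ with uniformly bounded distortion (\cite[Theorem A]{BGS}; see also \cite{GO}). We also use Kalton's theorem \cite{Kal} that a Banach space $X$ embeds into $L_1$ if $\ell_1(X)$ embeds into $L_0$.

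\begin{thm}\label{main}
For a sparse metric space $M$, these five conditions are equivalent.
\begin{enumerate}
\item $\fz(M)$ is isomorphic to a subspace of an $L_1$-space.
\item $\fz(M)$ embeds coarsely or uniformly into a Hilbert space.
\item For some $k$ and $\eta>0$, no $(1+\eta)$-complemented subspace of $\fz(M)$ is $(1+\eta)$-isomorphic to $\fz(D_k)$.
\item $M$ has bounded rank.
\item For some $\Lambda$, every finite subset of $M$ carries a random tree with $\ee\,d_T\le\Lambda d$.
\end{enumerate}
The implications $(5)\Rightarrow(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ hold for every metric space.
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$ The square root of the distance of an $L_1$-space is Hilbertian.

$(2)\Rightarrow(3)$ Suppose that (3) fails. Let $X$ be the $\ell_1$-sum of countably many copies of each $\fz(D_k)$. Along a geodesic of $D_j$, the graph $D_{j+k}$ contains isometrically $2^j$ scaled copies of $D_k$ placed end to end. So $\fz(D_{j+k})$ contains the $\ell_1$-sum of $2^j$ copies of $\fz(D_k)$. Hence $X$ is finitely representable in a separable subspace $Y$ of $\fz(M)$.

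If (2) holds, then $Y$ embeds linearly into $L_0$, by \cite{Ran} in the coarse case and \cite{AMM} in the uniform case. By Nikishin's theorem it embeds into $L_{1/2}$ (see \cite[Chapter 8]{BL}). Taking an ultrapower, $X$ embeds into $L_{1/2}$, and hence into $L_0$. As $X=\ell_1(X)$, Kalton's theorem embeds $X$ into $L_1$. This contradicts \cite{BGS}.

$(3)\Rightarrow(4)$ is Theorem \ref{copies}, and $(4)\Rightarrow(5)$ is Theorem \ref{trees}.

$(5)\Rightarrow(1)$ This is Charikar's observation \cite{Cha}. If $\mu$ is supported by a finite set with random tree $T$, then $\|\mu\|\le\ee\|\mu\|_{\fz(T)}\le\Lambda\|\mu\|$, and each $\fz(T)$ is an $\ell_1$-space \cite{God}. An ultraproduct over the finite subsets of $M$ gives the embedding.
\end{proof}

In particular the spaces $\fz(D_k)$ are minimal among the free spaces of sparse spaces which do not embed into $L_1$.

\begin{cor}
Let $X$ be a Banach space which does not contain the spaces $\fz(D_k)$ with uniformly bounded distortion. If $M$ is sparse and $\fz(M)$ embeds isomorphically into $X$, then $\fz(M)$ embeds isomorphically into an $L_1$-space.
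\end{cor}

Together with \cite{NS,GO}, the theorem also shows that $\fz(\rr^2)$ and the free space of the union of the Laakso graphs contain every $\fz(D_k)$ almost isometrically and almost $1$-complemented. The implication $(4)\Rightarrow(5)$ is a converse, for all minor-free metrics, to the result of \cite{GNRS} that diamonds embed badly into random trees.

\section{A subset of a product of two trees}

Sparse spaces have finite Nagata dimension at the level of their finite subsets, with uniform constants, and one would like to assume no more than this in Theorem \ref{main}. We show that the implication $(4)\Rightarrow(1)$ would then be false. Recall that subsets of a product of two trees have Nagata dimension at most $2$ \cite{LaS}. The example is a version of the Diestel--Leader graph.

\begin{prop}
There is a subset $M$ of a product of two trees in which no pair has $\frac1{20}$-rank at least $1$, and such that $\fz(M)$ does not embed into an $L_1$-space.
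\end{prop}

\begin{proof}
Let $M$ consist of the pairs $(t,g)$, where $t\in\zz$ and $g$ is a finitely supported map from $\zz$ to $\bigoplus_\nn\zz/2\zz$. To two points $(t,g)$ and $(t',g')$ associate the smallest interval $[a,b]$ containing $t$, $t'$ and the support of $g-g'$. Their distance is $b-a$, and points at distance $0$ are identified. The pairs $(t,g|_{(-\infty,t)})$ form a tree under restriction, and so do the pairs $(t,g|_{(t,\infty)})$. The two tree distances are $t+t'-2a$ and $2b-t-t'$, and their mean is $b-a$.

Put $\eps=1/20$. Suppose that the two points above have $\eps$-rank at least $1$, and put $D=b-a$. In each of the two chains, the intervals of the steps cover $[a,b]$ and have length at most $2\eps D$. The points of $[a,b]$ covered twice, or covered by a step which is not good, form a set of measure at most $3\eps D$. So there is a non-integer $u\in(a+2\eps D,b-2\eps D)$ which is covered by exactly one step $\sigma_i$ of each chain $C_i$, both steps being good.

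The intervals of the steps before $\sigma_i$ all lie on one side of $u$, and so do those after it. These sides are opposite, since $a$ and $b$ are covered. Say $t<u<t'$. Let $g''$ equal $g'$ to the left of $u$ and $g$ to the right. Then $\sigma_i^-$ is within $|\sigma_i|$ of $(\lfloor u\rfloor,g'')$. Hence $d(\sigma_0,\sigma_1)\le|\sigma_0|+|\sigma_1|$, which is impossible for good steps.

Now fix $k$. For $0\le t\le2^k$, let $2^j$ be the reduced denominator of $t/2^k$, and let $H_t$ be the subgroup of $(\zz/2\zz)^k$ on which the first $j$ coordinates vanish. The vertices of $2^kD_k$ are the pairs $(t,w+H_t)$, and its edges join $(t,w+H_t)$ to $(t+1,w+H_{t+1})$.

Let $M_k$ consist of the points $(t,g)$ with $0\le t\le2^k$, with $g$ supported in $[0,2^k]$ and with $g(s)\in H_s$ there. Define $\Pi:M_k\to2^kD_k$ by $\Pi(t,g)=(t,\sum_sg(s)+H_t)$. Two points of $M_k$ at distance $D$ are joined by at most $2D$ moves $(t,g)\to(t\pm1,g)$, so $\Pi$ is $2$-Lipschitz.

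Conversely, send $(t,w+H_t)$ to the law of $(t,g)\in M_k$, where $g$ is uniform subject to $\sum_sg(s)=w$. This is well defined, because $H_0$ is the whole group and the point $(t,g)$ does not depend on $g(t)$. Using the same $g$ at both ends of an edge shows that this map induces a contraction $\fz(2^kD_k)\to\fz(M_k)$. It is a right inverse of the operator induced by $\Pi$. So $\fz(M)$ contains every $\fz(D_k)$ with distortion at most $2$, and \cite{BGS} applies.
\end{proof}

This space fails condition (3) of Theorem \ref{main}. We do not know whether (3) implies (1) for every space of finite Nagata dimension.

\end{document}
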